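\documentclass[a4paper,12pt,leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{(1)}
\setlist{nosep}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
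\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Coker}{\mathrm{Coker}}
\newcommand{\Img}{\mathrm{Im}}
\newcommand{\length}{\mathrm{length}}
\newcommand{\qf}[1]{\langle #1\rangle}

\numberwithin{equation}{section}

\begin{document}

\title{A reciprocity law for \'etale and crystalline intersection forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the intersection forms on the $\ell$-adic and crystalline
cohomology of a smooth projective variety of even dimension in
characteristic $p$ obey Hilbert reciprocity. Together with the real form
predicted by the Hodge standard conjecture, their Witt classes are the
localizations of one explicit class over $\Q$. The variety need not lift to
characteristic zero, and $p=2$ is allowed. As applications, we obtain
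Ogus's conjectural formula for the crystalline discriminant and a
congruence for abstract Hodge numbers.
\end{abstract}

\section{Introduction}\label{s.intro}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $W$ be
its ring of Witt vectors, and let $\Fr$ be the Frobenius automorphism of
$K=W[1/p]$. A \emph{quadratic space} is a finite-dimensional vector space
with a nondegenerate symmetric bilinear form. We write $\cW(F)$ for the Witt
ring of a field $F$ of characteristic zero and identify an integer $a$ with
$a\qf{1}$. Let $\nu\in\cW(\Q)$ be the class of the norm form of the
quaternion algebra ramified exactly at $p$ and $\infty$. Its image is zero in
$\cW(\Q_\ell)$ for $\ell\neq p$, has order $2$ in $\cW(\Q_p)$, and equals $4$
in $\cW(\R)=\Z$.

A \emph{quadratic isocrystal} is a quadratic space $H$ over $K$ with a
$\Fr$-semilinear bijection $\varphi$ such that $\qf{\varphi x,\varphi
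y}=\Fr\qf{x,y}$. The fixed vectors form a quadratic space $H^{\varphi=1}$
over $\Q_p$. Let $H_{>0}$ be the part of positive slope, and let $\deg$
denote the sum of the slopes of an isocrystal, which is an integer. We put
\[w(H)=[H^{\varphi=1}]+\deg(H_{>0})\,\nu\in\cW(\Q_p).\]
This class records the discriminant and the Kottwitz invariant of $H$ (Lemma
\ref{l.kappa}).

Let $X$ be a smooth projective scheme over $k$ of pure even dimension $n=2r$,
with Betti numbers $b_j(X)$. The cup product makes
$H_\ell(X)=H^n(X,\Q_\ell(r))$ a quadratic space for $\ell\neq p$, and makes
$H_p(X)=H^n(X/W)[1/p](r)$ a quadratic isocrystal. Here $\varphi$ is $p^{-r}$
times the crystalline Frobenius.

\begin{defn}\label{d.w}
For each place $v$ of $\Q$, the \emph{local Witt class} $w_v(X)\in\cW(\Q_v)$
is given by
\[w_\ell(X)=[H_\ell(X)],\qquad w_p(X)=w(H_p(X)),\qquad
w_\infty(X)=\tau(X)=\sum_j(-1)^jb_{2j}(X).\]
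\end{defn}

The integer $\tau(X)$ is the signature obtained by giving the sign $(-1)^j$
to the Lefschetz component of $H^n$ coming from the primitive part of
$H^{2j}$, as in the Hodge standard conjecture. In particular,
$\lvert\tau(X)\rvert\le b_n(X)$.

There is no Weil cohomology over $k$ with rational coefficients. The
conjectural theory of motives over finite fields \cite{LR} nevertheless
imposes global relations on the local cohomology theories, once the
crystalline theory and a real term are included. Drinfeld formulated
conjectural reciprocity laws of this kind for local systems \cite[Appendix
E]{Drinfeld}, and Scholze conjectured that all the local theories come from
one theory with values in Kottwitz's global category \cite[Conjecture
9.5]{Scholze}. For the intersection form, the expected relation is that the
classes $w_v(X)$ come from $\cW(\Q)$. Our main result proves this and
identifies the global class. Let $\sigma(X)=\sum_a\chi(X,\Omega^a_X)$, which
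by Riemann-Roch is Hirzebruch's $L$-genus of $X$.

\begin{theorem}\label{t.main}
Let $X$ be a smooth projective scheme over $k$ of pure even dimension. Then
$\epsilon(X)=(\tau(X)-\sigma(X))/4$ is an integer, and for every place $v$ of
$\Q$ the class $w_v(X)$ is the image of
\[c(X)=\sigma(X)+\epsilon(X)\,\nu\in\cW(\Q).\]
In particular, the Clifford invariants of the $w_v(X)$, viewed in $\Q/\Z$,
have sum zero.
\end{theorem}

At $\ell\neq p$ the theorem reads $w_\ell(X)=\sigma(X)$. An $\ell$-adic
signature theorem was proved recently in \cite{Sig}, and we claim no novelty
at these places, although our proof covers them and does not use \cite{Sig}.
What is new is the place $p$, and with it the reciprocity law. If $X$ lifts
to characteristic zero, singular cohomology provides a rational form, and
its comparison with crystalline cohomology is a question of $p$-adic Hodge
theory, studied by Wintenberger \cite{Wintenberger}. Ancona \cite{Ancona} and
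Ancona and Marmora \cite{AM} used liftings and the product formula to obtain
results on the Hodge standard conjecture. For supersingular K3 surfaces the
$p$-adic form was computed by Ogus \cite{OgusK3}.

The determinant of a quadratic isocrystal $H$ has slope zero, so it has a
generator $e$ fixed by $\varphi$. We put
$d(H)=\qf{e,e}\in\Q_p^\times/\Q_p^{\times2}$.

\begin{cor}\label{c.Ogus}
We have $d(H_p(X))=(-1)^{(b_n(X)-\tau(X))/2}$. For a connected surface,
$d(H_p(X))=(-1)^{b_2(X)-1}$.
\end{cor}

For $p$ odd, this is the formula for the crystalline discriminant conjectured
by Ogus \cite[Section 3]{Ogus}. If moreover $X$ is defined over an extension
of $\F_p$ of odd degree, it can be deduced from Saito's theorem on the de
Rham discriminant \cite{SaitoDisc}.

\begin{cor}\label{c.form}
There exists a quadratic space $T$ over $\Q$ of signature $\tau(X)$ such that
$T\otimes\Q_\ell\simeq H_\ell(X)$ for all $\ell\neq p$ and
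$[T\otimes\Q_p]=w_p(X)$. If $H_p(X)$ is isoclinic, then $T\otimes\Q_p\simeq
H_p(X)^{\varphi=1}$.
\end{cor}

In the isoclinic case over $\overline{\F}_p$, the Tate conjecture and the
standard conjectures predict that one can take for $T$ the space of algebraic
classes of codimension $r$.

Let $h'_a$ be the multiplicity of $p^a$ as an elementary divisor of Frobenius
on $H^n(X/W)$ modulo torsion. These are Mazur's abstract Hodge numbers. They
differ in general from the Hodge numbers of $X$.

\begin{cor}\label{c.Hodge}
Assume $p$ odd. Then $\sum_{a<r}(r-a)h'_a\equiv\epsilon(X)\pmod 2$.
\end{cor}

The left-hand side is the exponent of $q$ in the theorem of Elsenhans and
Jahnel on the value at $-1$ of the characteristic polynomial of Frobenius
\cite[Theorem 1.9]{EJ}. Only its parity matters there, and this is now given
by Betti and Chern numbers.

\begin{remark}
Theorem \ref{t.main} concerns the whole middle cohomology. We do not prove
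reciprocity for summands cut out by correspondences. The conjectures of
Drinfeld and Scholze remain open in general.
\end{remark}

The proof goes through the double covers of $X$ attached to a sufficiently
ample line bundle. In Section~\ref{s.spec}, we study the behavior of $w_v$
under specialization. In Section~\ref{s.double}, we degenerate the double
covers to two copies of $X$, one of them blown up. This reduces the theorem
to the part $V$ of their cohomology that does not come from $X$. We then
compute the Witt classes of $V$ at other points of the parameter space. In
Section~\ref{s.two}, for $p=2$, we use a purely inseparable cover, where $V$
is spanned by vanishing cycles. In Section~\ref{s.odd}, for $p$ odd, we read
off the discriminants from a Frobenius element without eigenvalues $\pm1$,
and the Hasse invariant at $p$ from the Hodge numbers of $V$.

\section{Witt classes under specialization}\label{s.spec}

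We will use the following standard facts on Witt rings \cite{MH}. Let $I$ be
the ideal of classes of even rank. The signed discriminant identifies $I/I^2$
with $F^\times/F^{\times2}$, and $2\qf{2}=2$. For $v$ finite,
$I^2\subseteq\cW(\Q_v)$ has order $2$. Its generator is $\nu$ if $v=p$, and
is $4$ if $v=2$. We call a class \emph{unimodular} if it is represented by a
unimodular $\Z_v$-lattice. Such classes form a subring, which meets $I^2$
trivially if $v$ is odd.

The class $w(H)$ is additive in orthogonal sums and does not change under
extension of $k$. If the form is multiplied by $a\in\Q_p^\times$, then $w(H)$
is multiplied by $\qf{a}$.

\begin{lemma}\label{l.iso}
Let $J$ be a totally isotropic sub-isocrystal of a quadratic isocrystal $H$.
Then $w(H)=w(J^\perp/J)+\deg(J)\,\nu$.
\end{lemma}

\begin{proof}
Isocrystals are semisimple, and a complement of $J$ in $J^\perp$ is
nondegenerate. Splitting it off, we may assume $J=J^\perp$. Then $H\simeq
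J\oplus J^\vee$ as an isocrystal, so $J^{\varphi=1}$ is Lagrangian in
$H^{\varphi=1}$. Moreover,
$\deg(H_{>0})=\deg(J_{>0})-\deg(J_{<0})\equiv\deg(J)\pmod 2$.
\end{proof}

Let $U$ be a quadratic space over $\Q_p$ of dimension $\ge3$ and let
$G=\SO(U)$. The Kottwitz homomorphism $\kappa\colon G(K)\to\pi_1(G)=\Z/2$
depends only on $G_K$. It is functorial, sends $\mu(p)$ to the class of $\mu$
for every cocharacter $\mu$ of $G_K$, and vanishes on the $W$-points of a
reductive model. Two elements of $G(K)$ are $\Fr$-conjugate if and only if
they have the same Newton point and the same image under $\kappa$. See
\cite[4.13 and Section 7]{Kottwitz}.

\begin{lemma}\label{l.kappa}
Let $H$ be a quadratic isocrystal.
\begin{enumerate}
\item We can write $H=(U_K,b\,\Fr)$ with $U$ a quadratic space over $\Q_p$
  and $b\in\SO(U)(K)$. For any such presentation, $U$ has determinant $d(H)$
  and $w(H)\equiv[U]\pmod{I^2}$.
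\item If $\dim H\ge3$, then $w(H)=[U]+\kappa(b)\,\nu$ for any such
  presentation.
\item Assume that $p$ is odd and that $M\subseteq H$ is a self-dual
  $W$-lattice. Then $w(H)-\length(M/(M\cap\varphi^{-1}M))\,\nu$ is
  unimodular.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose a basis of $H_{>0}$ and the dual basis of $H_{<0}$. Let $U'$ be
the $\Q_p$-span of these bases and of $H^{\varphi=1}$. It is a $\Q_p$-form of
the quadratic space $H$, and $[U']=[H^{\varphi=1}]$. Let $\Fr'$ be the
semilinear map fixing $U'$. Then $\varphi=b'\Fr'$, where $b'$ lies in the
subgroup $\GL(H_{>0})$ of $\SO(H)$. This is a presentation, and
$w(H)=[U']+\deg(H_{>0})\nu$. In any presentation, $\varphi$ fixes the line
$\det U$, so $U$ has determinant $d(H)$. Thus $[U]\equiv[U']\pmod{I^2}$.

(2) We have $\kappa(b')\equiv\deg(H_{>0})$ by functoriality, and
$\Fr'=b''\Fr$ with $b''=b'^{-1}b$. The Newton point of $b''$ is trivial. Thus
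$\kappa(b'')=0$ if and only if $b''=h\,\Fr(h)^{-1}$ for some $h\in G(K)$,
that is, if and only if $U'=hU$ for some $h\in G(K)$. Since $U$ admits a
reflection, this means $U'\simeq U$. Therefore $[U']=[U]+\kappa(b'')\nu$, and
(2) follows.

(3) Adding a constant unimodular lattice, we may assume $\dim H\ge3$. The
lattice $M$ has an orthonormal basis, and $\varphi$ multiplies its top
exterior product by $\pm1$. If the sign is $-1$, we multiply one basis vector
by a square root of a nonsquare unit of $\Z_p$. The $\Z_p$-span $M_0$ of the
resulting basis is unimodular, and $\varphi=b\,\Fr$ with $b\in G(K)$, where
$G=\SO(M_0)$. By the Cartan decomposition, $b\in G(W)\mu(p)G(W)$ for some
cocharacter $\mu$. The length in (3) is the sum of the positive weights of
$\mu$ on $M$. Its parity is the class of $\mu$ in $\pi_1(G)$, namely
$\kappa(b)$. We conclude by (2).
\end{proof}

Let $R=W[[t]][1/p]$, with $\Fr(t)=t^p$. This is a principal ideal domain with
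group of units $p^\Z W[[t]]^\times$. Let $k'$ be an algebraic closure of
$k((t))$ and let $K'=W(k')[1/p]$. We have Frobenius-equivariant homomorphisms
$R\to K$, $t\mapsto0$, and $R\to K'$, $t\mapsto[t]$. The second one is
injective. A \emph{$\varphi$-module} is a finitely generated $R$-module $\cH$
with an isomorphism $\Fr^*\cH\simeq\cH$. Every $\varphi$-module is free,
because $\Fr^*$ multiplies the $K$-dimension of the torsion submodule by $p$.
Applying this to kernels and cokernels, we see that a morphism of
$\varphi$-modules that becomes an isomorphism over $K'$ is an isomorphism.

\begin{prop}\label{p.family}
Let $\cH$ be a $\varphi$-module with a perfect symmetric pairing
$\cH\otimes\cH\to R$ compatible with Frobenius. Then
$w(\cH\otimes K)=w(\cH\otimes K')$.
\end{prop}

\begin{proof}
Adding a constant quadratic space, we may assume that the rank is at least
$3$. Let $e$ generate $\det\cH$ and write $\varphi e=ue$. The relation
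$u^2\qf{e,e}=\Fr\qf{e,e}$ shows that $u\in W[[t]]^\times$. Multiplying $e$ by
a unit of $W$, we may assume $u\equiv1\pmod t$. Multiplying it next by
$\prod_{i\ge0}\Fr^i(u)$, we may assume $\varphi e=e$. Then
$\qf{e,e}\in\Q_p^\times$.

Choose a quadratic space $U$ over $\Q_p$ of the same rank and a generator
$e_U$ of $\det U$ with $\qf{e_U,e_U}=\qf{e,e}$. The isometries from $U_R$ to
$\cH$ carrying $e_U$ to $e$ form an $\SO(U)$-torsor with Frobenius structure.
It defines an $\SO(U)$-isocrystal on the perfection of
$\operatorname{Spec}k[[t]]$. Now for every connected reductive group $G$ over
$\Q_p$, the Kottwitz invariant of a $G$-isocrystal on a scheme of
characteristic $p$ is locally constant (\cite[Corollary 3.11]{RR},
\cite[Corollary III.2.8]{FS}). The assertion follows from Lemma \ref{l.kappa}
(2).
\end{proof}

Let $\cZ$ be a connected, projective, strictly semistable scheme over
$k[[t]]$ of relative dimension $n=2r$, with special fiber $Z_0$ and geometric
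generic fiber $Z'$ over $k'$. Its log crystalline cohomology over $W[[t]]$,
for the log structure defined by $t$, is a perfect complex. It commutes with
derived base change, and its Frobenius is an isogeny (\cite[Section 2]{HK},
\cite[Section 1]{Beilinson}). After inverting $p$, the cohomology groups
$\cH^j$ are therefore $\varphi$-modules. Being free, they commute with base
change. Thus $\cH^j\otimes K'$ is the crystalline cohomology of $Z'$, and
$\cH^j\otimes K$ is the Hyodo-Kato cohomology of $Z_0$.

Let $h$ be the first Chern class of an ample line bundle on $\cZ$. Then $h^n$
is a basis of $\cH^{2n}(n)$, since this holds over $K'$. We define
$\tr\colon\cH^{2n}(n)\to R$ by sending $h^n$ to its degree on $Z'$. The
resulting pairing on $\cH^n(r)$ is perfect, again because this holds over
$K'$. Proposition \ref{p.family} gives
\begin{equation}\label{e.limit}
w_p(Z')=w(\cH^n(r)\otimes K).
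\end{equation}

\begin{cor}\label{c.const}
In a smooth projective family of pure even relative dimension over a
connected Noetherian $\F_p$-scheme, the classes $w_v$ of the geometric fibers
are constant.
\end{cor}

\begin{proof}
For $v\neq p$ this follows from smooth and proper base change. Every
specialization of points of the base is induced by a morphism from
$\operatorname{Spec}k[[t]]$ for some algebraically closed field $k$, so the
case $v=p$ follows from \eqref{e.limit}.
\end{proof}

Now assume that $k=\overline{\F}_p$, that $n>0$, and that $\cZ$ comes from
$\F_q[[t]]$. Assume also that no three components of $Z_0$ meet. Let $A$ be
the disjoint union of the components $A_i$, and let $Y$ be the disjoint union
of the $A_i\cap A_j$ for $i<j$. Fix a finite place $v$. We write $H^*$ for
$v$-adic \'etale cohomology if $v\neq p$, and for rigid cohomology if $v=p$.
Let $\rho\colon H^*(A)\to H^*(Y)$ be the difference of the two restriction
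maps, and let $\gamma$ be its transpose. We put
\begin{align*}
C&=\Coker\bigl(\rho\colon H^{n-1}(A)(r)\to H^{n-1}(Y)(r)\bigr),\\
J&=\Img\bigl(\gamma\colon H^{n-2}(Y)(r-1)\to H^n(A)(r)\bigr).
\end{align*}

\begin{prop}\label{p.deg}
We have $b_n(Z')=b_n(A)-2\dim J+2\dim C$, and
\[w_v(Z')=\begin{cases}
w_v(A)&v\neq p,\\
w_p(A)+(\deg C+\deg J)\,\nu&v=p.
\end{cases}\]
If $v\neq p$ and $C\neq0$, then a lifting of Frobenius to the Galois group of
$\F_q((t))$ has an eigenvalue of weight $-1$ on $H_v(Z')$.
\end{prop}

\begin{proof}
We may enlarge $\F_q$. Put $\Psi^*=H^*(Z')$ if $v\neq p$ and
$\Psi^*=\cH^*\otimes K$ if $v=p$. There is a specialization map
$\mathrm{sp}\colon H^*(Z_0)\to\Psi^*$. It is a ring homomorphism compatible
with Frobenius and with first Chern classes. For $v=p$, it is the map from
convergent to log convergent cohomology, the latter being identified with
rational log crystalline cohomology by \cite[Theorem 3.1.1]{Shiho}.

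We first check that $\tr\circ\mathrm{sp}$ is the sum of the trace maps on
$H^{2n}(Z_0)(n)=\bigoplus_iH^{2n}(A_i)(n)$. The two linear forms agree on
products of first Chern classes of line bundles on $\cZ$, since both compute
the intersection number on $Z'$. Such products span. Indeed, the vectors
$h^{n-1}c_1(\cO(-A_i))$ are the rows of a Laplacian with positive weights on
the connected dual graph. They span the hyperplane of sum zero, which does
not contain $h^n$.

Let $E$ be the kernel of $\rho$ on $H^n(A)(r)$. Then $E^\perp=J$. The two
normal bundles of $Y$ are dual to each other, so $\rho\gamma=0$ and
$J\subseteq E$. The weight spectral sequence (\cite{RZ} for $v\neq p$, and
\cite{Mokrane}, \cite{Nakkajima} for $v=p$) converges to $\Psi^*$ and is
compatible with Frobenius. The rows of its first page are, up to sign,
\[H^{j-2}(Y)(-1)\xrightarrow{\gamma}H^j(A)\xrightarrow{\rho}H^j(Y).\]
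The $j$-th row is pure of weight $j$ (\cite{WeilII}, \cite{KM}), so the
sequence degenerates on the second page. Hence
$\Psi^n(r)=\Psi_{-1}\oplus\Psi_0\oplus\Psi_1$ with $\Psi_i$ of weight $i$,
where $\Psi_{-1}\simeq C$ and $\dim\Psi_0=\dim E/J$. The projectors are
polynomials in the $q$-Frobenius with rational coefficients. In particular,
they commute with $\varphi$ if $v=p$. The pairing is nondegenerate on
$\Psi_0$ and puts the isotropic subspaces $\Psi_{\pm1}$ in duality.

By the Mayer-Vietoris sequence, the part of weight $0$ of $H^n(Z_0)(r)$ maps
isomorphically onto $E$. We obtain a map $E\to\Psi_0$, which preserves the
pairings by the second paragraph. Its kernel is thus contained in the radical
$J$ of $E$. Comparing dimensions, we find that it induces an isometry
$E/J\simeq\Psi_0$. All the assertions follow. For $v=p$, we use
\eqref{e.limit} and apply Lemma \ref{l.iso} to $\Psi_{-1}$ and to $J$.
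\end{proof}

\section{Double covers}\label{s.double}

We begin with the first assertion of Theorem \ref{t.main}. Recall that the
odd Betti numbers of a smooth projective variety are even, by the hard
Lefschetz theorem \cite[4.1.5]{WeilII}. The weak and hard Lefschetz theorems
also hold in rational crystalline cohomology, which has the same Betti
numbers and, over a finite field, the same characteristic polynomials of
Frobenius as $\ell$-adic cohomology \cite{KM}.

\begin{lemma}\label{l.four}
We have $\sigma(X)\equiv(-1)^r\chi(X)\equiv\tau(X)\pmod 4$, where $\chi(X)$
is the Euler characteristic.
\end{lemma}

\begin{proof}
We have $\chi(X)=\sum_a(-1)^a\chi(\Omega^a_X)$, and
$\chi(\Omega^a_X)=\chi(\Omega^{n-a}_X)$ by Serre duality. Thus
$\sigma(X)-(-1)^r\chi(X)$ is $4$ times the sum of the $\chi(\Omega_X^a)$ for
$a<r$ and $r-a$ odd. In the same way, Poincar\'e duality gives
$\tau(X)\equiv(-1)^r\sum_jb_{2j}(X)$. Finally, the sum of the odd Betti
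numbers is divisible by $4$.
\end{proof}

We prove the rest of Theorem \ref{t.main} by induction on $n$, the case $n=0$
being clear. By spreading out and Corollary \ref{c.const}, we may assume
$k=\overline{\F}_p$. We may also assume that $X$ is connected of dimension
$n\ge2$. We denote by $\F_q$ a finite field over which all the chosen data
are defined.

\begin{notation}\label{n.L}
Fix a very ample line bundle $L$ on $X$. Replacing it by a power, we may
assume the following.
\begin{enumerate}[(a)]
\item $H^j(X,\Omega_X^a\otimes L^{-i})=0$ for all $j<n$, $i\ge1$ and
  $a\ge0$.
\item Sections of $L^2$ take arbitrary values at any four distinct points,
  and have arbitrary $2$-jets at any point.
\item For a smooth divisor $Y$ of $L$, the even integer
  $m=b_{n-1}(Y)-b_{n-1}(X)$ is positive.
\end{enumerate}
For (c), note that $\lvert\chi(Y)\rvert$ tends to infinity with the power,
while the other Betti numbers of $Y$ are fixed by weak Lefschetz. Choose
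$s_0\in H^0(X,L)$ and $g_0\in H^0(X,L^2)$ such that $Y=\{s_0=0\}$ and
$B=\{s_0=g_0=0\}$ are smooth of dimensions $n-1$ and $n-2$.

For $(s,g)\in H^0(X,L)\oplus H^0(X,L^2)$, let $\pi\colon Z_{s,g}\to X$ be the
double cover defined in the total space of $L$ by
\[z^2+sz=g.\]
Let $S$ be the open subscheme of the affine space of pairs $(s,g)$ over which
$Z_{s,g}$ is smooth. For a geometric fiber $Z$ over $S$ and a finite place
$v$, let $V_v$ be the orthogonal complement of $\pi^*H_v(X)$ in $H_v(Z)$. Its
dimension $N$ and its class
\[w_v(V)=w_v(Z)-\qf{2}w_v(X)\]
do not depend on $Z$, by Corollary \ref{c.const}. We put
$w_\infty(V)=(-1)^rN$.
\end{notation}

The following is an analogue of Hirzebruch's formula for the signature of a
ramified covering \cite{Hirzebruch}.

\begin{prop}\label{p.double}
The pair $(s_0,tg_0)$ is an $\F_q((t))$-point of $S$. At this point, a
lifting of Frobenius has an eigenvalue of weight $-1$ on $V_\ell$ for
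$\ell\neq p$. For every place $v$,
\begin{equation}\label{e.double}
w_v(V)=\qf{2}w_v(X)-w_v(B)+(-1)^r\tfrac m2\,\nu.
\end{equation}
\end{prop}

\begin{proof}
Consider $Z_{s_0,tg_0}$ over $\F_q[[t]]$. With $y=z+s_0$, its equation is
$zy=tg_0$. The special fiber consists of two copies of $X$ meeting along $Y$.
The scheme is strictly semistable outside the locus $z=y=g_0=t=0$, which is a
copy of $B$. Near this locus, $z$, $y$, $g_0$ are part of a system of \'etale
coordinates on the total space of $L$.

Let $\cZ$ be the blow-up of the ideal $(z,t)$, which is invertible outside
$B$. In the chart $t=zt'$, the equation becomes $y=t'g_0$, so that $z$, $t'$,
$g_0$ are part of a system of coordinates. In the chart $z=tz'$, it becomes
$g_0=z'y$, which is smooth over the base. Thus $\cZ$ is strictly semistable,
and its generic fiber $Z$ is smooth. The special fiber is the union of $X$
and the blow-up $\tilde X$ of $X$ along $B$, glued along $Y$ and its strict
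transform. The blow-up formula gives $w_v(\tilde X)=w_v(X)-w_v(B)$ for $v$
finite.

We compute the spaces $C$ and $J$ of Proposition \ref{p.deg}. By weak and
hard Lefschetz, $H^{n-2}(Y)\simeq H^{n-2}(X)$ and $\gamma$ is injective. So
$J\simeq H^{n-2}(X)(r-1)$. The summand $H^{n-3}(B)(-1)$ of $H^{n-1}(\tilde
X)$ maps to $H^{n-1}(Y)$ by the Gysin map. Since $H^{n-3}(X)\to H^{n-3}(B)$
is surjective and $B$ is cut out on $Y$ by a section of $L^2$, its image is
contained in that of $H^{n-1}(X)$. So $C=(H^{n-1}(Y)/H^{n-1}(X))(r)$, of
dimension $m>0$. This gives the eigenvalue of weight $-1$, which cannot occur
in $H_\ell(X)$.

The determinants of the $q$-Frobenius on $J$ and $C$ are rational numbers of
absolute values $1$ and $q^{-m/2}$. For $v=p$, we thus have $\deg J=0$ and
$\deg C=-m/2$. Proposition \ref{p.deg} now gives
$w_v(Z)=2w_v(X)-w_v(B)+\frac m2\nu$ for all finite $v$. Since $2=2\qf{2}$ and
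$2\nu=0$ at these places, we obtain \eqref{e.double} there. The same
proposition gives
\[N=b_n(X)+b_{n-2}(B)-2b_{n-2}(X)+2m.\]
By weak Lefschetz and Poincar\'e duality, the first three terms add up to
$(-1)^r(\tau(X)-\tau(B))$. This is \eqref{e.double} for $v=\infty$.
\end{proof}

\section{Characteristic two}\label{s.two}

In this section $p=2$. We compute $w_v(V)$ by degenerating to a purely
inseparable cover. Degenerations to such covers were used by Koll\'ar
\cite{Kollar} to study rationality.

\begin{prop}\label{p.two}
For every place $v$, we have $w_v(V)=(-1)^rN\qf{2}$.
\end{prop}

\begin{proof}
We may assume $v$ finite. A section $g$ of $L^2$ has a well-defined
differential $dg\in H^0(X,\Omega^1_X\otimes L^2)$. At a zero of $dg$, the
Hessian of $g$ is an alternating form. As $n$ is even, Notation \ref{n.L} (b)
shows that the sections having a degenerate critical point at a given point
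of $X$ form a subset of codimension $n+1$. So we can choose $g$ with only
nondegenerate critical points. Let $N'$ be their number. The cover $Z_{0,g}$
is smooth except at the $N'$ points above them. There its projectivized
tangent cone is the smooth quadric $Y_0\subseteq\PP^n$ defined by
$z^2+Q(x)=0$, where $Q=\sum_{i=1}^rx_ix_{r+i}$.

A line joining $(0,g)$ to a point of $S$ gives a deformation of $Z_{0,g}$
over $\F_q[[t]]$ with smooth generic fiber. By the local structure of
ordinary quadratic singularities \cite[XV 1.3.2]{SGA7}, it is defined \'etale
locally at each singular point by $z^2+bz+c+Q(x)=0$, with $b,c\in
t\F_q[[t]]$. Smoothness of the generic fiber implies $b\neq0$. We replace
$\F_q((t))$ by a finite extension splitting the polynomials $z^2+bz+c$, and
keep the notation $\F_q$ and $t$. After a translation of $z$, the local
equations become
\[z^2+ut^ez+Q(x)=0,\qquad u\in\F_q[[t]]^\times,\quad e\ge1.\]

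Blow up such a point. In the chart where $t$ generates the exceptional ideal,
we find the same equation with $e-1$ in place of $e$. It is smooth over the
base if $e=1$. In the other charts, $t=yt'$ with $y$ one of $z,x_1,\dots,x_n$.
Along $t'=0$ the blow-up is smooth over $\F_q[[t]][y,t']/(yt'-t)$, because
$Y_0$ is smooth. After $e$ steps at each singular point, we thus obtain a
projective strictly semistable model. One component of its special fiber is
the blow-up $\tilde Z$ of the singular points of $Z_{0,g}$. To each
exceptional divisor of $\tilde Z$ is attached a chain consisting of $e-1$
$\PP^1$-bundles over $Y_0$, followed by a smooth quadric of dimension $n$.
Adjacent components meet along copies of $Y_0$, and no three components meet.

The cohomology of $Y_0$ is that of $\PP^{n-1}$. In Proposition \ref{p.deg}, we
therefore have $C=0$, and $J$ is spanned by algebraic classes, so that $\deg
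J=0$. Hence $w_v(Z)$ is the sum of the classes of the components, which are
as follows.
\begin{itemize}
\item The middle cohomology of a $\PP^1$-bundle over $Y_0$ is a plane spanned
  by algebraic classes, one of which comes from $Y_0$ and is isotropic. Its
  class is $0$.
\item For the smooth quadric, the sum and the difference of the two rulings
  form an orthogonal basis, with squares $2$ and $(-1)^r2$. Its class is
  $\qf{2}+(-1)^r\qf{2}$.
\item Since $Z_{0,g}\to X$ is a universal homeomorphism, the exact sequence
  of the blow-up gives $b_n(\tilde Z)\le b_n(X)+N'$. The space $H_v(\tilde
  Z)$ contains $H_v(X)$, with its form multiplied by $2$. It also contains
  the $r$-th powers of the $N'$ exceptional divisors. These have square $-2$
  and are orthogonal to each other and to $H_v(X)$. So equality holds, and
  $w_v(\tilde Z)=\qf{2}w_v(X)-N'\qf{2}$.
\end{itemize}
It follows that $w_v(V)=(-1)^rN'\qf{2}$.

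It remains to see that $N=N'$. The Gysin map from a copy of $Y_0$ to either
adjacent component is injective, and the dual graph is a tree. Thus $\gamma$
is injective. A singular point contributes $1+2e$ to $b_n(A)$ and $e$ to
$\dim J$. By Proposition \ref{p.deg}, $b_n(Z)=b_n(X)+N'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main} for $p=2$]
Here $\nu=4$, so that $c(X)=\tau(X)$. By induction, $w_v(B)=\tau(B)$.
Multiplying \eqref{e.double} by $\qf{2}$ and applying Proposition
\ref{p.two}, we get
\[w_v(X)=(-1)^r(N-2m)+\tau(B)\qf{2}\]
for all $v$. By Poincar\'e duality, $H^n(X/W)$ modulo torsion is a self-dual
lattice, so $d(H_2(X))$ has even valuation. Taking $v=2$ and using Lemma
\ref{l.kappa} (1), we see that $\tau(B)$ is even. The right-hand side is then
an integer independent of $v$. Taking $v=\infty$ shows that it equals
$\tau(X)$.
\end{proof}

\section{Odd characteristic}\label{s.odd}

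Assume now that $p$ is odd. Blowing up a point subtracts $1$ from $\sigma(X)$
and from every $w_v(X)$, and adds $n-1$ to $\chi(X)$. We may thus assume that
$\chi(X)$ is even, the choices of Notation \ref{n.L} being made after this
reduction.

Completing the square gives $Z_{s,g}\simeq Z_{0,s^2+4g}$. Let $P$ be the
affine space $H^0(X,L^2)$ over $\F_q$, and let $S_0\subseteq P$ be the open
subscheme of sections $g$ with smooth divisor $D$. Let $Z=Z_{0,g}$. A
superscript $-$ denotes the part on which the covering involution acts by
$-1$, so that $V_v=H_v(Z)^-$. The group $H^j(Z,\Q_\ell)^-$ is the compactly
supported cohomology of a lisse sheaf on the smooth affine scheme $X-D$. It
vanishes for $j<n$, and hence for $j>n$ by duality on $Z$. Thus
$N=\chi(X)-\chi(D)$. This is even, since $D$ has odd dimension, and it is
positive by Proposition \ref{p.double}.

\begin{lemma}\label{l.mono}
Let $\ell\neq p$. There exists a closed point of $S_0$ at which neither $1$
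nor $-1$ is an eigenvalue of Frobenius on $V_\ell$.
\end{lemma}

\begin{proof}
We use Larsen's alternative, as in Katz \cite{Katz}. The spaces $V_\ell$ form
a lisse sheaf on $S_0$, pure of weight $0$. Its geometric monodromy group
$\Gamma\subseteq\mathrm{O}(V_\ell)$ is reductive \cite[3.4.1]{WeilII}. Let
$\F_Q$ be a finite extension of $\F_q$, with quadratic character $\eta$
extended by $\eta(0)=0$. For $g\in S_0(\F_Q)$, with Frobenius $F_g$, counting
points gives
\[\tr(F_g,V_\ell)=Q^{-r}\sum_{x\in X(\F_Q)}\eta(g(x)).\]
The right-hand side is a well-defined real number for every $g\in P(\F_Q)$.
Expand its fourth power and average over $P(\F_Q)$. By Notation \ref{n.L}
(b), a quadruple of points contributes only if each point occurs an even
number of times. There are at most $3\,\#X(\F_Q)^2$ such quadruples. Hence
\[Q^{-\dim P}\sum_{g\in S_0(\F_Q)}\tr(F_g,V_\ell)^4\le3+o(1).\]
By the trace formula and \cite[3.3.1]{WeilII}, the left-hand side is, up to
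$o(1)$, the trace of the $Q$-Frobenius on the $\Gamma$-coinvariants of
$V_\ell^{\otimes4}$. The eigenvalues there have absolute value $1$, so the
upper limit of this trace is the dimension. Therefore
$\dim\mathrm{End}_\Gamma(V_\ell\otimes V_\ell)\le3$.

It follows that the trivial summand, the traceless symmetric square and the
exterior square are absolutely irreducible and pairwise nonisomorphic. In
particular, $V_\ell$ is absolutely irreducible, and the Lie algebra of
$\Gamma$ is either $0$ or all of $\bigwedge^2V_\ell=\mathfrak{so}(V_\ell)$.
Suppose that $\Gamma$ is finite. Every element of $\pi_1(S_0)$ normalizes
$\Gamma$, so some positive power of it centralizes $\Gamma$ and acts by
$\pm1$. This contradicts the existence of an eigenvalue of weight $-1$ in
Proposition \ref{p.double}. So $\Gamma\supseteq\SO(V_\ell)$.

As $N$ is even, the elements of $\pi_1(S_0)$ without eigenvalues $\pm1$ form
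a nonempty open subset. We conclude by Chebotarev's density theorem.
\end{proof}

\begin{prop}\label{p.disc}
There exists $u\in\cW(\Q)$ such that $w_v(V)\equiv u\pmod{I^2}$ for every
place $v$.
\end{prop}

\begin{proof}
We work at a closed point given by Lemma \ref{l.mono}. Let $F$ be its
Frobenius, acting on $V_v$ by a linear isometry. For $v=p$, $F$ commutes with
$\varphi$. By \cite{KM}, applied to $Z$ and to $X$, the characteristic
polynomial of $F$ has rational coefficients and does not depend on the finite
place $v$. Its roots come in pairs $\alpha,\bar\alpha=\alpha^{-1}$ of nonreal
numbers. Thus $d=\det(F-F^{-1})=\prod\lvert\alpha-\bar\alpha\rvert^2$, with
the product taken over the pairs, is a positive rational number independent
of $v$.

The form $\omega(x,y)=\qf{(F-F^{-1})x,y}$ is alternating and nondegenerate.
Its Pfaffian $\omega^{N/2}/(N/2)!$ is a generator of $\det V_v^\vee$ of
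square $d$, fixed by $\varphi$ if $v=p$. So $V_\ell$ has determinant $d$ for
$\ell\neq p$, and $d(V_p)=d$. By Lemma \ref{l.kappa} (1), we can take for $u$
the class of the form $(-1)^r\qf{1,\dots,1,d}$ of rank $N$.
\end{proof}

The crystalline cohomology of $X$ may have torsion, and its Hodge spectral
sequence need not degenerate. Neither difficulty arises for $V$. The next
statement is thus a form of Mazur's theorem on Frobenius and the Hodge
filtration, and we follow Nygaard's proof \cite{Nygaard}. Put $h^a=\dim
H^{n-a}(Z,\Omega^a_Z)^-$.

\begin{prop}\label{p.Mazur}
We have $H^j(Z,\Omega^a_Z)^-=0$ for $a+j\neq n$, $h^a=h^{n-a}$, and
$N=\sum_ah^a$. The class $w_p(V)-\sum_{a<r}(r-a)h^a\,\nu$ is unimodular.
\end{prop}

\begin{proof}
We have $(\pi_*\Omega^a_Z)^-=\Omega^a_X(\log D)\otimes L^{-1}$ \cite[Lemma
3.16]{EV}. By Notation \ref{n.L} (a), $H^j(D,\Omega^a_X|_D\otimes L^{-i})=0$
for $j<n-1$ and $i\ge1$. Consider the exact sequences
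\begin{gather*}
0\to\Omega_D^{a-1}\otimes L^{-2}\to\Omega^a_X|_D\to\Omega^a_D\to0,\\
0\to\Omega^a_X\to\Omega^a_X(\log D)\to\Omega_D^{a-1}\to0.
\end{gather*}
By induction on $a$, the first gives $H^j(D,\Omega^a_D\otimes L^{-i})=0$ for
$a+j<n-1$ and $i\ge1$. The second then gives the required vanishing for
$a+j<n$. Serre duality on $Z$ gives the vanishing for $a+j>n$ and the
symmetry of the $h^a$.

It follows that $R\Gamma(Z,\Omega^{\ge i})^-$ is concentrated in degree $n$.
By the Cartier isomorphism, the same holds for the canonical truncations
$\tau^{\le i}\Omega^\bullet$ and $\tau^{>i}\Omega^\bullet$. In particular,
$H^n(Z,\tau^{\le i}\Omega^\bullet)^-$ is a subspace of
$H^n(Z,\Omega^\bullet)^-$ of dimension $\sum_{a\le i}h^a$. The perfect
complex $R\Gamma(Z/W)^-$ has derived reduction modulo $p$ concentrated in
degree $n$. So it is a free $W$-module $M$ of rank $\sum_ah^a$, placed in
degree $n$. By Poincar\'e duality, $M$ is a self-dual lattice in $V_p$.

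Let $\Phi=p^r\varphi$ be the crystalline Frobenius, and let $\cN^i$ be the
Nygaard filtration of the de Rham-Witt complex of $Z$. There are functorial
quasi-isomorphisms
\[\cN^{i+1}/p\cN^i\simeq\Omega^{\ge i+1},\qquad
\cN^i/\cN^{i+1}\simeq\tau^{\le i}\Omega^\bullet,\]
the second induced by $p^{-i}\Phi$ (\cite{Nygaard}, \cite[Lemmas 8.2 and
8.3]{BMS}). The first shows inductively that $R\Gamma(Z,\cN^i)^-$ is a module
$M^i$ placed in degree $n$. The second then shows that $M^{i+1}\subseteq
M^i$, and that $p^{-i}\Phi$ maps $M^i/M^{i+1}$ injectively to $M/pM$, with
image of dimension $\sum_{a\le i}h^a$. By induction,
$M^i=M\cap\Phi^{-1}(p^iM)$. Hence $M\cap\varphi^{-1}M=M^r$ has colength
$\sum_{a<r}(r-a)h^a$ in $M$. We conclude by Lemma \ref{l.kappa} (3).
\end{proof}

At the prime $2$ we use Wu's formula, as Elsenhans and Jahnel do in
\cite{EJ}.

\begin{lemma}\label{l.Wu}
If $w_2(X)\equiv\sigma(X)\pmod{I^2}$, then $w_2(X)=\sigma(X)$.
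\end{lemma}

\begin{proof}
Let $\Lambda$ be the unimodular lattice $H^n(X,\Z_2(r))$ modulo torsion. Let
$\xi$ be the part of degree $r$ of $\prod_i(1+x_i+x_i^2+x_i^4+\cdots)$, where
the $x_i$ are the Chern roots of the tangent bundle. Wu's formula holds in
\'etale cohomology (\cite{Urabe}, \cite[Lemma 2.4 and Theorem 2.5]{Benoist}):
the total Steenrod square of the total Wu class is the total Chern class
modulo $2$. Thus $\xi$ lifts the Wu class of degree $n$, which means that
$\qf{x,x}\equiv\qf{\xi,x}\pmod 2$ for all $x\in\Lambda$.

The lattice $\Lambda\oplus\qf{1,-1}$ has an orthogonal basis, and
$\qf{\xi,\xi}$ is congruent modulo $8$ to the sum of its diagonal entries.
This sum is the oddity, which depends only on the Witt class of
$\Lambda\otimes\Q_2$ \cite[Chapter 15, Sections 5 and 6]{CS}. By assumption,
$w_2(X)$ is $\sigma(X)$ or $\sigma(X)+4$. So it suffices to show that
$\qf{\xi,\xi}\equiv\sigma(X)\pmod 8$. This is a congruence between Chern
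numbers. It holds for closed stably almost complex manifolds, by Hirzebruch's
signature theorem and van der Blij's lemma \cite[II 5.2]{MH}. It therefore
holds for $X$, because the Chern numbers of a smooth projective variety over
any field are those of such a manifold \cite[Theorem 8.2]{Merkurjev}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main} for $p$ odd]
Put $\delta_v=w_v(X)-c(X)$. By definition, $\delta_\infty=0$. By induction,
$w_v(B)=c(B)$ for all $v$.

Let us first show that $\delta_v\in I^2$. By \eqref{e.double} and Proposition
\ref{p.disc}, every $\delta_v$ is congruent modulo $I^2$ to the rational
class $\delta=\qf{2}(u+c(B))-c(X)$. Since $\delta_\infty=0$, the signature of
$\delta$ is divisible by $4$. Thus $\delta$ has even rank and positive signed
discriminant. For $v$ finite, $H_v(X)$ contains a self-dual lattice by
Poincar\'e duality, so this discriminant has even valuation at $v$. It is
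therefore a square, and $\delta\in I^2$.

For $\ell\neq2,p$, the class $\delta_\ell$ is also unimodular, hence zero.
Lemma \ref{l.Wu} gives $\delta_2=0$. At $p$, it follows from \eqref{e.double}
and Proposition \ref{p.Mazur} that $\delta_p-\lambda\nu$ is unimodular, where
\[\lambda=\sum_{a<r}(r-a)h^a+\frac m2+\epsilon(X)-\epsilon(B).\]
As $\delta_p-\lambda\nu$ lies in $I^2$, it is zero. It remains to show that
$\lambda$ is even.

The tangent bundle of $Z$ has class $\pi^*([T_X]+[L]-[L^2])$. Let $x=c_1(L)$
and let $\mathcal{L}(X)$ be Hirzebruch's class, attached to the power series
$y/\tanh y$. Then
\begin{align*}
\sigma(Z)&=\int_X\mathcal{L}(X)\frac{\tanh 2x}{\tanh x}\\
&=\int_X\mathcal{L}(X)(2-\tanh x\tanh 2x)=2\sigma(X)-\sigma(B).
\end{align*}
Hence $\sigma(X)-\sigma(B)=\sigma(Z)-\sigma(X)=\sum_a(-1)^ah^a$, by
Proposition \ref{p.Mazur}. On the other hand, \eqref{e.double} for $v=\infty$
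gives $\tau(X)-\tau(B)=(-1)^r(\sum_ah^a-2m)$. Subtracting and using
$h^a=h^{n-a}$, we obtain
\[(-1)^r\bigl(\epsilon(X)-\epsilon(B)\bigr)
=\sum_{\substack{a<r\\ r-a\text{ odd}}}h^a-\frac m2.\]
Thus $\lambda$ is even.
\end{proof}

We return to an arbitrary algebraically closed field $k$ of characteristic
$p>0$.

\begin{proof}[Proof of Corollaries \ref{c.Ogus}, \ref{c.form} and \ref{c.Hodge}]
By Lemma \ref{l.kappa} (1) and Theorem \ref{t.main}, $d(H_p(X))$ is the
determinant of a quadratic space of dimension $b_n(X)$ whose class is
congruent to $\sigma(X)$, and hence to $\tau(X)$, modulo $I^2$. It is
therefore the determinant of the diagonal form with entries $\pm1$ of rank
$b_n(X)$ and signature $\tau(X)$. This proves Corollary \ref{c.Ogus}.

Let $T_0$ be the anisotropic representative of $c(X)$. At every place it is
Witt equivalent to a space of dimension $b_n(X)$. By the Hasse-Minkowski
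theorem, $\dim T_0\le b_n(X)$. Adding hyperbolic planes, we obtain a space
$T$ of dimension $b_n(X)$. Spaces with the same dimension and the same Witt
class are isometric, which proves Corollary \ref{c.form}.

Finally, assume $p$ odd and let $M$ be $H^n(X/W)$ modulo torsion. The length
of $M/(M\cap\varphi^{-1}M)$ is $\sum_{a<r}(r-a)h'_a$. By Lemma \ref{l.kappa}
(3) and Theorem \ref{t.main}, the class
$(\epsilon(X)-\sum_{a<r}(r-a)h'_a)\nu$ is unimodular, hence zero. This proves
Corollary \ref{c.Hodge}.
\end{proof}

\end{document}
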